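\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=26mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\db}[1]{\llbracket #1\rrbracket}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ab}{\mathrm{Z}}
\newcommand{\cu}{\mathrm{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\bx}{\mathbf{x}}

\begin{document}

\title{The Jamneshan--Tao conjecture with quasipolynomial bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an inverse theorem with quasipolynomial bounds for the Gowers norms of every order on every finite abelian group. A 1-bounded function of $U^{k+1}$-norm at least $\delta$ correlates with a degree-$k$ nilsequence on the same group, whose dimension is polylogarithmic in $1/\delta$. The complexity and the reciprocal of the correlation are quasipolynomial in $1/\delta$. The bounds do not depend on the rank of the group, its exponent, or the primes dividing its order.
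\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The following norms, introduced by Gowers \cite{Gow}, govern the counting of linear patterns in abelian groups. We write $\Delta_hf(x)=f(x+h)\ov{f(x)}$, $e(\theta)=e^{2\pi i\theta}$ and $\db{n}=\{0,1\}^n$.

\begin{defn}
The \emph{$U^k$-norm} of a function $f$ on a finite abelian group $\ab$ is given by $\|f\|_{U^k}^{2^k}=\E_{x,h_1,\dots,h_k\in\ab}\,\Delta_{h_1}\cdots\Delta_{h_k}f(x)$.
\end{defn}

An inverse theorem describes the bounded functions for which such a norm is large. Work on these theorems has had two aims: to cover all groups, and to obtain good bounds.

As for the first aim, Green, Tao and Ziegler treated the integers \cite{GTZ}, and Bergelson, Tao and Ziegler treated $\mb F_p^n$ \cite{BTZ,TZ}. Candela and Szegedy proved a theorem for all finite abelian groups in terms of nilspaces \cite{CS}. Jamneshan and Tao conjectured that nilmanifolds always suffice \cite[Conjecture 1.11]{JT}, and proved this for $U^3$. The conjecture was then established for groups of bounded exponent by Jamneshan, Shalom and Tao \cite{JST}. Candela, Gonz\'alez-S\'anchez and Szegedy proved it for groups of bounded rank \cite{CGSrank}, and recently in general \cite{CGSemb}. These last three results give no bounds.

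As for the second aim, the first good bounds for norms of all orders are due to Manners \cite{Man} and to Gowers and Mili\'cevi\'c \cite{GM}. Quasipolynomial bounds for $U^{k+1}$ were obtained by Leng, Sah and Sawhney in the integers \cite{LSS}, and by Mili\'cevi\'c in $\mb F_p^n$ for $p>k$ \cite{Mil2}. More is known in low order. There are polynomial bounds in $\mb F_p^n$ for $U^3$ \cite{GGMT} and for $U^4$ \cite{GP}, and there is a quantitative theory of $U^4$ on wide classes of groups \cite{Mil1}.

\subsection{Main results}
We achieve both aims at once. It is convenient to measure the complexity of a nilmanifold in coordinates. If the coordinates of two Euclidean spaces carry weights, we call a polynomial map between them \emph{weighted} if each of its coordinates has weighted degree at most the weight of that coordinate.

\begin{defn}\label{def:nil}
Let $M\ge3$. A \emph{nilmanifold of degree $s$ and size $M$} is a quotient $X=N/\Gamma$ of the following kind. The group $N$ is $\mb R^D$, where $D\le\log M$, with coordinates of weights in $\{1,\dots,s\}$. Its identity is $0$, its group law is a weighted polynomial map with coefficients bounded by $M$, and $\Gamma=\mb Z^D$ is a subgroup. We use the right-invariant Riemannian metric that is Euclidean at $0$.

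A map $g:\ab\to X$ is \emph{polynomial} if its composition with a surjective homomorphism $\mb Z^r\to\ab$ lifts to a weighted polynomial map $\mb Z^r\to N$, the coordinates of $\mb Z^r$ having weight $1$. A \emph{nilsequence of degree $s$ and size $M$} is a function $F\circ g$ with $g$ as above and $F:X\to\mb C$ 1-bounded and $M$-Lipschitz.
\end{defn}

These are filtered nilmanifolds in the usual sense, the $j$-th subgroup consisting of the points whose coordinates of weight less than $j$ vanish. The unit vectors yield a Mal'cev basis whose structure constants have height quasipolynomial in $M$. The maps $g$ are polynomial in the sense of \cite{JT}.

\begin{theorem}\label{thm:main}
For every $k\in\mb N$ there is $C_k>0$ with the following property. Let $0<\delta\le1$ and $M=\exp\big((\log(10/\delta))^{C_k}\big)$. For every finite abelian group $\ab$ and every 1-bounded $f:\ab\to\mb C$ with $\|f\|_{U^{k+1}}\ge\delta$, there is a nilsequence $F\circ g$ on $\ab$, of degree $k$ and size $M$, such that
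\[
\big|\E_{x\in\ab}f(x)\ov{F(g(x))}\big|\ge 1/M .
\]
\end{theorem}

The converse holds with bounds of the same shape (Lemma \ref{lem:converse}). The theorem provides nilsequences, as the conjecture asks. We do not claim that on groups of bounded exponent they can be replaced by polynomial phases with the same bounds.

The proof is by induction on $k$. For many $t$, the inductive hypothesis gives a nilsequence $\chi_t$ of degree $k-1$ correlating with $\Delta_tf$. It is determined only up to a factor of lower order, which may depend on $t$ arbitrarily. The usual approach makes $\chi_t$ linear in $t$ and then symmetrizes, and this is where small primes cause trouble. We proceed instead in four steps.
\begin{enumerate}
\item We use $f$ itself to remove the arbitrary factor (Section \ref{sec:remove}).
\item We show that what remains is essentially the derivative of one function $\psi$ (Section \ref{sec:integrate}).
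\item We show that the $(k+1)$-fold derivative of $\psi$ along a cube is nearly determined by the values of one polynomial map of degree $k-1$ at the vertices (Section \ref{sec:top}).
\item We use nilspace theory to approximate any such $\psi$ by nilsequences (Section \ref{sec:nilspace}).
\end{enumerate}
Sections \ref{sec:back} and \ref{sec:families} contain the tools, and Section \ref{sec:proof} concludes.

No earlier inverse theorem is used. The main external inputs are Sanders's Bogolyubov--Ruzsa theorem \cite{San}, Chang's lemma \cite{Cha}, and the splitting of extensions of free nilspaces \cite{CGSfree}. We also adapt several known ideas. Recovering a biased function from its derivatives is due to Bogdanov and Viola \cite{BV}; see also \cite{HS}. Nilmanifolds of polynomial orbits are used in \cite[Proposition C.2]{GTZ} and \cite[\S4]{CGSrank}. Treating all obstructions of one degree in a single step is the source of efficiency in \cite{Leng}. Step (1) plays the role of the approximate cohomology arguments in \cite{Mil2,GP}. Lemma \ref{lem:cover} is a quantitative form of the construction in \cite{CGSemb}.

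\section{Background on nilsequences}\label{sec:back}

Implied constants depend only on $k$, and all degrees are at most $k$. We write $M^*$ for any quantity bounded by $\exp((\log M)^{O(1)})$.

\subsection{Basic facts}
Let $X$ have degree $s$ and size $M$. Its group operations are polynomials of bounded degree in $O(\log M)$ variables. This gives the following routine facts (compare the appendices of \cite{GTorb,Leng}).

\begin{enumerate}
\item[(N1)] There are at most $M^*$ such nilmanifolds, and a product of $(\log M)^{O(1)}$ of them has size $M^*$. On $[-M,M]^D$ the metric is Euclidean up to a factor $M^*$. The space $X$ has a partition of unity by $M^*$ functions that are $M^*$-Lipschitz and have supports of diameter at most $1/M$. Hence Lipschitz functions of $O(1)$ variables can be expanded in products of functions of one variable.
\item[(N2)] The coordinates of weight $s$ give a free isometric action of a torus $\T_X$, and $X/\T_X$ has degree $s-1$. A \emph{vertical character} of frequency $\lambda$ is a function with $F(\zeta y)=e(\lambda\cdot\zeta)F(y)$ for $\zeta\in\T_X$. There is a list of $M^*$ vertical characters such that every 1-bounded $M$-Lipschitz function is uniformly within $1/M$ of a combination of them. For $|\lambda|\le M$ there are $M^*$ vertical characters $F_a$ of frequency $\lambda$ with $\sum_a|F_a|^2=1$. All coefficients, frequencies and Lipschitz constants here are at most $M^*$.
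\item[(N3)] Let $d\le\log M$, and let $\Lambda\le\mb Z^d$ be generated by vectors of length at most $M$. Then $(\log M)^{O(1)}$ of these vectors generate $\Lambda$, and $\Lambda$ has a basis of vectors of length at most $M^*$. If $\zeta\in\T^d$ and $\|\lambda\cdot\zeta\|\le\eta$ for all the generators, then $\zeta$ is within $M^*\eta$ of $\Lambda^\perp$.
\end{enumerate}
We also need two facts about metric spaces.
\begin{enumerate}
\item[(N4)] If $|F(a)-F(b)|\le\eta+M\,d(p(a),p(b))$ for all $a,b$ in some set, then on this set $F$ is within $O(\eta)$ of an $O(M)$-Lipschitz function of $p$. For real $F$, take $y\mapsto\inf_a(F(a)+M\,d(p(a),y))$.
\item[(N5)] Given a probability measure on $X$, or on its quotient by a closed subgroup of $\T_X$, there is a partition into $M^*$ cells of diameter at most $1/M$ such that, for all $r>0$, the $r$-neighbourhood of the cell boundaries has measure at most $M^*\sqrt r$. To obtain it, cover by balls of random radii.
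\end{enumerate}
Take in (N5) the distribution of a polynomial map $g:\ab\to X$. We call the map sending $x$ to the cell of $g(x)$ a \emph{labelling of degree $s$}. Every 1-bounded function of the labelling is within $\eta$ in $L^2$ of a nilsequence of size $(M/\eta)^*$.

The next lemma places exponentially many translates of $g$ on one small nilmanifold.

\begin{lemma}[Jets]\label{lem:jets}
Let $g:\ab\to X$ be polynomial, and let $w\in\ab^m$ with $m\le\log M$. There is a nilmanifold $\wh X$ of degree $s$ and size $M^*$, depending only on $X$ and $m$, with $\T_{\wh X}=\T_X$. There are a polynomial map $\wh g:\ab\to\wh X$ and $M^*$-Lipschitz maps $\mathrm{ev}_v:\wh X\to X$ commuting with $\T_X$, such that
\[
g(x+v\cdot w)=\mathrm{ev}_v(\wh g(x))\qquad(v\in\db m).
\]
The map $\mathrm{ev}_0$ is induced by a coordinate projection that is a homomorphism. The maps $\mathrm{ev}_v$ depend on $g,w$ only through a point $p\in[0,1]^{D'}$, where $D'\le\log M^*$, and they are $M^*$-Lipschitz in $p$.
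\end{lemma}

\begin{proof}
Let $P$ be the group of weighted polynomial maps $\mb Z^m\to N$. Expand each coordinate in the binomials $\binom v\alpha$. In a coordinate of weight $j$, give the coefficient of $\binom v\alpha$ the weight $j-|\alpha|\ge0$. The group law of $P$ is then weighted, and the integer points $P(\mb Z)$ are the maps into $\Gamma$. The points whose coordinates of weight $0$ vanish form a normal subgroup $\wh N$. Put $\wh X=\wh N/(\wh N\cap P(\mb Z))$.

Lift $g$ to $\wt g:\mb Z^r\to N$, lift $w$, and put $p_x(v)=\wt g(x+v\cdot w)$. Each coordinate of $p_x$ is a polynomial in $x$ of degree at most its weight, so $p_x\wh N$ is constant. Hence there are $p\in P$ and $\gamma\in P(\mb Z)$ with $p^{-1}p_x\gamma\in\wh N$ for all $x$. We can take both to be supported on the coordinates of weight $0$, and those of $p$ to lie in $[0,1)$. Let $\wh g(x)$ be the class of $p^{-1}p_x\gamma$, which depends only on the image of $x$ in $\ab$. Put $\mathrm{ev}_v(y)=p(v)y(v)\Gamma$.
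\end{proof}

In particular, a product of translates of vertical characters of $g$ whose frequencies sum to zero is a nilsequence of degree $s-1$.

\begin{lemma}\label{lem:converse}
If $\alpha$ is 1-bounded and $|\E\,\alpha\ov\nu|\ge1/M$ for a nilsequence $\nu$ of degree $s$ and size $M$, then $\|\alpha\|_{U^{s+1}}\ge1/M^*$.
\end{lemma}

\begin{proof}
This is trivial for $s=0$. By (N2) we may assume that $\nu$ is a vertical character. Then $|\E\,\alpha\ov\nu|^2=\E_h\E_x\Delta_h\alpha\,\ov{\Delta_h\nu}$, and $\Delta_h\nu$ has degree $s-1$. Apply induction.
\end{proof}

\begin{lemma}[Sampling]\label{lem:sample}
For a 1-bounded function $\phi$ on a finite abelian group $A$,
\[
\E_{w\in A^m}\E_{x\in A}\big|\E_{v\in\db m}\phi(x+v\cdot w)-\E\phi\big|^2\le2^{-m}.
\]
\end{lemma}

\begin{proof}
The points $x+v\cdot w$ are uniform and pairwise independent.
\end{proof}

By Markov's inequality, a single $w$ serves for most members of any collection of functions $\phi$.

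\subsection{Conventions for the inductive step}
For $k=1$, Theorem \ref{thm:main} follows from Parseval's identity. From now on we fix $k\ge2$, assume the theorem for smaller values of $k$, and fix $\ab,f,\delta$. Put
\[
\ell=\log(10/\delta),\qquad L=\ell^{C},\qquad \ve=e^{-L}.
\]
The constant $C=C(k)$ is chosen last, and no implied constant depends on it.
\begin{itemize}
\item A quantity is \emph{controlled} if it is at most $\exp(L^{O(1)})$. All sizes of nilmanifolds, nilsequences and labellings, and all Lipschitz constants, are understood to be controlled.
\item A subset of a finite set is \emph{dense} if the reciprocal of its density is controlled. A quantity is \emph{large} if it is at least $\exp(-\ell^{O(1)})$.
\item We write $A\approx B$ if $\|A-B\|_{L^2}\le\ve^c$ for a constant $c=c(k)>0$. We use this only for functions bounded by $\exp(\ell^{O(1)})$. For $C$ big enough, this relation survives the loss of a factor $L^{O(1)}\exp(\ell^{O(1)})$, and it is the same for $L^1$ as for $L^2$.
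\item The letters $\eta,\eta'$ denote small parameters with controlled reciprocal, chosen in terms of the objects already constructed.
\end{itemize}
A dense set may have density far below $\ve$. So when we assert an approximation for $t$ in a dense set, we mean that it holds for \emph{each} such $t$, with the same $c$. If an error is small on average over the set, we discard the exceptional $t$ without comment. We often use that $L^{O(1)}$ bounded real parameters can be fixed up to an error $\eta$ by passing to a dense subset.

\section{Families of nilsequences}\label{sec:families}

In this section we study nilsequences that depend arbitrarily on a parameter. Let $r\in\{2,4\}$. For $t\in\ab^{r-1}$ and $x\in\ab$, put $x_1=x$, $x_{i+1}=x_i+t_i$ and $\bx=(x_1,\dots,x_r)$.

\begin{defn}
Let $\mc T\subset\ab^{r-1}$ be dense. A \emph{family of degree $s$} on $\mc T$ is a collection of functions
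\[
\nu_t(x)=F\big(g_t(x),\pi(x_1),\dots,\pi(x_r)\big)=F(g_t(x),\pi(\bx))\qquad(t\in\mc T).
\]
Here $g_t:\ab\to X$ is polynomial of degree $s$, the map $\pi$ is polynomial of degree $k-1$, and $F$ is 1-bounded and Lipschitz. Only $g_t$ may depend on $t$.

A \emph{test} on $X\times\ab^r$ is a finite sum $\sum_jc_jF_j(y)\prod_i\alpha_{j,i}(x_i)$. Here $\sum_j|c_j|$ is controlled, the $F_j$ are 1-bounded and Lipschitz, and the $\alpha_{j,i}$ are arbitrary 1-bounded functions. A \emph{kernel} is a test with $r=2$ and no variable $y$, bounded by $\exp(\ell^{O(1)})$.
\end{defn}

Sums and products of tests are tests. By (N1), Lipschitz functions of $(y,\pi(\bx))$ are uniformly within $\eta$ of tests, and we treat them as tests.

\begin{lemma}\label{lem:vertex}
Let $\nu_t$, for $t\in\ab^{r-1}$, be nilsequences of degree $k-2$ and size $M$. Let $\alpha_i$ be 1-bounded, and suppose that $\E_t|\E_x\nu_t(x)\prod_i\alpha_i(x_i)|\ge1/M$. Then $\|\alpha_i\|_{U^k}\ge1/M^*$ for each $i$. Moreover, the average remains at least $1/M^*$ when the $\alpha_i$ are replaced by suitable nilsequences of degree $k-1$ and size $M^*$.
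\end{lemma}

\begin{proof}
Absorb phases into the $\nu_t$ to remove the absolute values. For the first claim, fix the relative positions of the points other than $x_i$, which reduces us to $r=i=2$. By Cauchy--Schwarz in $x$,
\[
\E_{t,t'}\E_x\,\nu_t(x)\ov{\nu_{t'}(x)}\,\alpha_2(x+t)\ov{\alpha_2(x+t')}\ge M^{-2}.
\]
Lemma \ref{lem:converse} gives $\E_h\|\Delta_h\alpha_2\|_{U^{k-1}}\ge1/M^*$, as required.

For the second claim, write the average as $\E\,\alpha_i\ov D$. Then $\E\,D\ov D\ge M^{-2}$, so the first claim applies with $D$ in place of $\alpha_i$. By the inductive hypothesis $D$ correlates with a nilsequence, and this can replace $\alpha_i$. Do this for each $i$ in turn.
\end{proof}

The next result splits the coordinates of top degree into those that can be rotated freely and those that are determined by data of lower degree.

\begin{proposition}\label{prop:split}
Let $1\le s\le k-2$. Let $g_t:\ab\to X$ be polynomial of degree $s$ for $t$ in a dense set $\mc T$, let $\Phi$ be a test, and let $\eta$ be given. After passing to a dense subset of $\mc T$, there is a subgroup $K=\Lambda^\perp\le\T_X$, with $\Lambda$ generated by controlled vectors, such that the following hold.
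\begin{enumerate}
\item[(a)] For every $t\in\mc T$ and every $\zeta\in K$, we have $|\E_x\Phi(\zeta g_t(x),\bx)-\E_x\Phi(g_t(x),\bx)|\le\eta$.
\item[(b)] Let $F(g_t(x),\pi(\bx))$ be a family with $F$ invariant under $K$, and let $\eta'$ be given. Then every dense subset of $\mc T$ has a dense subset on which this family is within $\eta'$ in $L^2$ of a family of degree $s-1$. The subset and the new polynomial maps depend on $F$ only through its Lipschitz constant.
\end{enumerate}
\end{proposition}

\begin{proof}
By (N2), $\Phi$ is uniformly within $\eta/4$ of a sum of a controlled number $M$ of tests $\Phi_\lambda$, where $\Phi_\lambda$ is built from vertical characters of frequency $\lambda$. Let $\Lambda_t$ be generated by the $\lambda$ with $|\E_x\Phi_\lambda(g_t(x),\bx)|\ge\eta/4M$. By (N3) we can choose $J\le L^{O(1)}$ generators $\lambda_1,\dots,\lambda_J$ among these, and we may assume that they do not depend on $t$. Let $K$ be their annihilator. Rotation by $\zeta\in K$ fixes $\Phi_\lambda$ for $\lambda\in\Lambda_t$, and the other terms have small mean. This proves (a).

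Fix $j$, and consider any subset of $\mc T$ with at least $|\mc T|/2J$ elements. Apply Lemma \ref{lem:vertex} to a suitable term of $\Phi_{\lambda_j}$. We obtain a vertical character $\chi_j$ of frequency $\lambda_j$ and a product $\alpha_j(\bx)$ of nilsequences of degree $k-1$ such that
\[
\beta_j=\E_x\chi_j(g_t(x))\alpha_j(\bx)
\]
has controlled reciprocal on a dense part of this subset. Remove this part and repeat. All but $|\mc T|/2J$ elements of $\mc T$ are then covered by a controlled number of parts. Half of $\mc T$ is covered for every $j$. Passing to a dense subset, we may therefore assume that all the $\chi_j,\alpha_j$ are independent of $t$.

We now prove (b). Let $\eta''$ be small in terms of $\eta'$, $\Lambda$ and the Lipschitz constant of $F$. Choose $w$ by Lemma \ref{lem:sample}, and use Lemma \ref{lem:jets} to define
\[
E_j(y,\bx)=\beta_j^{-1}\E_{v\in\db m}\chi_j(\mathrm{ev}_v y)\,\alpha_j(x_1+v\cdot w,\dots,x_r+v\cdot w).
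\]
With $m=L^{O(1)}$ and for most $t$, we have $|E_j(\wh g_t(x),\bx)-1|\le\eta''$ for all $j$, outside a set of $x$ of density $\eta''$. Fix the $\beta_j$ and the parameter $p$ of Lemma \ref{lem:jets} on a dense subset. Then $E_j$ is a Lipschitz function of $(y,\pi'(\bx))$ independent of $t$, where $\pi'$ has degree $k-1$ and includes $\pi$. It has frequency $\lambda_j$ in $y$.

Consider two pairs $(y,\bx)$, $(y',\bx')$ at which all $E_j$ are within $O(\eta'')$ of $1$. Let $d$ be the distance between their images under $(y,\bx)\mapsto(\T_Xy,\pi'(\bx))$. Then $y'$ is within $d$ of some $\zeta y$. Comparing the values of $E_j$ and using (N3), we see that $\zeta$ is within $M_1\eta''+M_2d$ of $K$, where $M_1,M_2$ are controlled and $M_1$ does not depend on $\eta''$. By (N4), $F(\mathrm{ev}_0y,\pi(\bx))$ is close at such pairs to a Lipschitz function of $(\T_Xy,\pi'(\bx))$. Since $\wh X/\T_X$ has degree $s-1$, this proves (b).
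\end{proof}

\begin{corollary}\label{cor:lower}
Let $0\le s\le k-2$. Let $g_t:\ab\to X$ have degree $s$, let $\Phi$ be a test on $X\times\ab^r$, and let $\nu$ be a family of degree $k-2$ on $\mc T$. On a dense subset of $\mc T$ there is a family $\nu'$ of degree $s$ with
\[
\big|\E_x\Phi(g_t(x),\bx)(\nu_t(x)-\nu'_t(x))\big|\le\ve .
\]
The same holds if $\Phi$ and the function $F$ defining $\nu$ depend on a parameter $\omega$ in a finite set, and we average over $\omega$. The polynomial maps in $\nu'$ do not depend on $\omega$.
\end{corollary}

\begin{proof}
Suppose that $\nu_t=F(g'_t,\pi)$ has degree $s'>s$. Apply Proposition \ref{prop:split} to $(g_t,g_t')$ and the test $\E_\omega\Phi F$. The torus acts only on the variable $g'_t$. So by (a) we can replace $F$ by its average over $K$, and by (b) we can then lower the degree. Repeat at most $k$ times.
\end{proof}

We use Chang's lemma \cite{Cha} in the following form. If $B\subset\ab$ is dense, there is a homomorphism $\gamma:\ab\to\T^d$ with $d\le L^{O(1)}$ such that every character $\xi$ with $|\E_{x\in B}\xi(x)|\ge\frac12$ is a $\{0,\pm1\}$-combination of the coordinates of $\gamma$. Let $\mu$ be the probability measure proportional to a narrow Lipschitz bump function of $\gamma$. Then $|\wh\mu(\xi)-1|\le\eta$ for all these $\xi$, and $\phi*\mu$ is a Lipschitz function of $\gamma$ for every 1-bounded $\phi$.

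\begin{lemma}[Freezing a label]\label{lem:freeze}
Let $u:\ab\to\mc U$ be a labelling of degree $k-1$, and let $1/\kappa$ be controlled. There is a labelling $u_0$ of degree $1$, defined by a homomorphism $\gamma$, with the following property. For $i$ in a finite set, let $E_i:\ab\times\mc U\to[0,1]$, and let $S_i\subset\ab$ have density at least $\kappa$. Suppose that $\E_xE_i(x,u(x+s))\approx0$ for $s\in S_i$. Then there is a function $u^*:\ab\to\mc U$ of $u_0$ such that $\E_xE_i(x,u^*(x))\approx0$ for a dense set of $i$.
\end{lemma}

\begin{proof}
Let $\Xi$ be the set of characters at which some $1_{u=a}$ has a Fourier coefficient of modulus at least $\eta$. Its cardinality is controlled. Approximate $1_{u=a}$ closely by a nilsequence $\nu_a$. By Lemma \ref{lem:sample} there is $w$ such that, for most $x$ and all $\xi\in\Xi$, the value $\xi(x)$ is within $\frac1{10}$ of
\[
\wh{\nu_a}(\xi)^{-1}\,\E_v\,\nu_a(x+v\cdot w)\ov{\xi(v\cdot w)},\qquad a=a(\xi).
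\]
By Lemma \ref{lem:jets} these are Lipschitz functions of one polynomial map. So there is a dense set on which every $\xi\in\Xi$ is within $\frac14$ of a constant. Apply Chang's lemma to this set, and put $p_a=1_{u=a}*\mu$. All Fourier coefficients of $1_{u=a}-p_a$ are at most $2\eta$. By Parseval's identity,
\[
\E_{s\in S_i}\E_x\sum_ap_a(x+s)E_i(x,a)\le\E_{s\in S_i}\E_xE_i(x,u(x+s))+2\eta|\mc U|\kappa^{-1/2}\approx0 .
\]
Choose a good $s$ for each $i$. Since $p_a$ is Lipschitz in $\gamma$, the same $s$ serves for a dense set of $i$. Let $u_0$ be a sufficiently fine labelling defined by $\gamma$. On each of its cells, choose the value of $u^*$ at random with probabilities $p_a(x+s)$, where $x$ is a point of the cell.
\end{proof}

A \emph{rectangle} in $B\subset\ab$ is a quadruple in $B^4$ with $t_1-t_2=t_3-t_4$. It is \emph{flat} for a kernel $v$ if
\[
v(x,y)\,\ov{v(x',y)}\;\ov{v(x,y')}\,v(x',y')\approx1
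\]
as a function of $x$, where $y=x+t_1=x'+t_2$ and $y'=x+t_3=x'+t_4$.

\begin{proposition}\label{prop:factor}
Let $B\subset\ab$ be dense and let $\Omega$ be a finite set. For $\omega\in\Omega$, let $v_\omega$ be a kernel and $\nu_\omega$ a family of degree $k-2$ on $B$, with polynomial maps independent of $\omega$. Take all approximations in $L^2(\Omega\times\ab)$. Suppose that $v_\omega(x,x+t)\approx\nu_{\omega,t}(x)$ and $|\nu_{\omega,t}|\approx1$ for $t\in B$.
\begin{enumerate}
\item[(i)] Suppose that every dense subset of $B$ contains a dense set of flat rectangles. Then $v_\omega(x,x+t)\approx\alpha_\omega(x)\alpha'_\omega(x+t)$ on a dense subset of $B$, where $\alpha_\omega,\alpha'_\omega$ are unimodular functions of one labelling of degree $k-1$.
\item[(ii)] If $v_\omega(x,y)=a_\omega(x)a'_\omega(y)$ with $a_\omega,a'_\omega$ unimodular, then $a_\omega$ and $a'_\omega$ are $\approx$ functions of one labelling of degree $k-1$.
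\end{enumerate}
\end{proposition}

\begin{proof}
We suppress $\omega$. Apply Corollary \ref{cor:lower} with $s=0$ and the test $\ov v$. On a dense subset of $B$, the function $v(x,x+t)$ has inner product $\approx1$ with a 1-bounded family of degree $0$. Hence $v(x,x+t)\approx G(u(x),u(x+t))$ there, with $u$ a labelling and $|G|=1$.

This subset contains a dense set of flat rectangles. In the flatness relation for $G$, freeze first $u(y')$ and then $u(x')$ by Lemma \ref{lem:freeze}. For a dense set of $t$ we obtain
\[
G(u(x),u(x+t))\approx G(u(x),b^*(x))\;\ov{G(a^*(x),b^*(x))}\;G(a^*(x),u(x+t)),
\]
where $a^*,b^*$ are functions of a labelling defined by a homomorphism $\gamma$. Fix $\gamma(t)$ up to a small error, and let $t_0$ be one of the remaining $t$. By (N5) we can replace $a^*(x)$ by $a^*(x+t-t_0)$ in the last factor. This proves (i).

In (ii) all rectangles are flat. So (i) gives $(a\ov\alpha)(x)\approx(\ov{a'}\alpha')(x+t)$ for $t$ in a dense set $B'$. Average over $t\in B'$ and use Parseval's identity. All but $\ve^c$ of the Fourier mass of each of these two functions lies on characters with $|\E_{B'}\xi|\ge\frac12$. So each is $\approx$ its convolution with the measure $\mu$ from Chang's lemma.
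\end{proof}

\section{Removing the dependence on the shift}\label{sec:remove}

The goal of this section is the following result. Its main point is that the kernel $v$ in (U4) does not depend on $t$.

\begin{proposition}\label{prop:U}
There are a dense set $B\subset\ab$ and, for $t\in B$, nilsequences $\chi_t$ of degree $k-1$ and unimodular functions $U_t$, with the following properties.
\begin{enumerate}
\item[(U1)] Both $|\E\,\Delta_tf\,\ov{\chi_t}|$ and $|\E_x\chi_t(x)V(x,x+t)|$ are large. Here $V$ is a kernel such that each function $V(\cdot,\cdot+t)$ is an average of nilsequences of degree $k-1$ and size $\exp(\ell^{O(1)})$.
\item[(U2)] We have $\chi_t\approx U_t\nu_t$ for a family $\nu$ of degree $k-2$. Each $U_t$ is $\approx$ a nilsequence of degree $k-1$.
\item[(U3)] Let $w_1,\dots,w_m\in\ab$ with $m\le L^{O(1)}$. Every dense subset of $B$ has a dense subset on which all the $\Delta_{w_j}U_t$ are $\approx$ families of degree $k-2$.
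\item[(U4)] We have $U_t(x)\approx v(x,x+t)$ for a kernel $v$ that has a dense set of flat rectangles in $B$.
\end{enumerate}
\end{proposition}

For $r=4$ we call $t$ a \emph{cycle}. We put $t_4=-t_1-t_2-t_3$ and $x_5=x_1$, so that $x_{i+1}=x_i+t_i$ on each of the four sides.

We have $\E_t\|\Delta_tf\|_{U^k}^{2^k}\ge\delta^{2^{k+1}}$. Apply the inductive hypothesis, (N1), (N2) and the pigeonhole principle. We obtain a set $H$ of large density and nilsequences $\chi_t=\chi\circ g_t$, for $t\in H$, of degree $k-1$ and size $\exp(\ell^{O(1)})$. Here $\chi$ is a fixed vertical character, and $\mathrm{Re}\,\E\,\Delta_tf\,\ov{\chi_t}$ is large for $t\in H$.

Put $A_1(x,x+t)=A_3(x,x+t)=1_H(t)\chi_t(x)$ and $A_2(x,y)=A_4(x,y)=\ov{A_1(y,x)}$. Define
\[
\chi^i_t(x)=A_i(x,x+t),\qquad b(t)=\E_x\prod_{i=1}^4\chi^i_{t_i}(x_i).
\]
Two applications of Cauchy--Schwarz show that $\E_tb(t)$ is large. So there is a set $\mc Q$ of cycles, of large density, on which both $|b(t)|$ and $|\E_{t_2',t_3'}b(t_1,t_2',t_3')|$ are large. The first sides of these cycles satisfy (U1), with
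\[
V(x,y)=\E_{x_3,x_4}A_2(y,x_3)A_3(x_3,x_4)A_4(x_4,x).
\]

The next lemma recovers the top coordinate of $\chi^i_t$ from its lower coordinates and from $f$.

\begin{lemma}\label{lem:start}
After passing to a dense subset of $\mc Q$, the following hold for each side $i$ and all $t\in\mc Q$. There are functions $z^i_{t_i}$ with $|z^i_{t_i}|\approx1$, given by a fixed vertical character of polynomial maps of degree $k-1$. The function $\chi^i_{t_i}\ov{z^i_{t_i}}$ is $\approx$ a family of degree $k-2$, and
\[
z^i_{t_i}(x)\approx R_i(g^i_{t_i}(x),x,x+t_i),
\]
where $g^i_{t_i}$ has degree $k-2$ and $R_i$ is a test bounded by $\exp(\ell^{O(1)})$. Moreover, $\prod_iz^i_{t_i}(x_i)$ is $\approx$ a family of degree $k-2$ on $\mc Q$.
\end{lemma}

\begin{proof}
The numbers $\beta_i=\E\,\Delta_{t_i}f\,\ov{\chi^i_{t_i}}$ have large modulus. By Lemma \ref{lem:sample} there is $w\in\ab^m$, with $m=O(L)$, such that for most cycles in $\mc Q$
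\begin{equation}\label{eq:lln}
\E_v\big(\Delta_{t_i}f\,\ov{\chi^i_{t_i}}\big)(x+v\cdot w)\approx\beta_i,\qquad
\E_v\prod_i\chi^i_{t_i}(x_i+v\cdot w)\approx b(t).
\end{equation}
Pass to a dense subset on which the $\beta_i$, the number $b=b(t)$ and the parameters $p$ of Lemma \ref{lem:jets} are fixed up to a small error.

On side $i$, the vector $(\chi^i_{t_i}(x+v\cdot w))_v$ is then a fixed vector-valued vertical character of a polynomial map into $\wh X$. Let $g^i_{t_i}$ be the projection of that map to $\wh X/\T_X$. Take a fine partition of this quotient, as in (N5) for the average of the distributions of the $g^i_{t_i}$. For each cell $a$ there is a vector $J_a$ such that, when $g^i_{t_i}(x)\in a$,
\[
\chi^i_{t_i}(x+v\cdot w)=z\,J_a(v)+O(\ve)\quad\text{for all }v,\qquad\text{where }z=z(x),\ |z|=1 .
\]
By \eqref{eq:lln} we may ignore the cells with $\|J_a\|_{L^2}<|\beta_i|/2$. On the others, $z$ is $\approx$ the inner product of our vector with $J_a/\|J_a\|_{L^2}^2$. This defines the vertical character $z^i_{t_i}$. Now \eqref{eq:lln} reads
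\[
z^i_{t_i}(x)\approx\beta_i^{-1}\E_v\ov{J_a(v)}\,f(x+t_i+v\cdot w)\ov{f(x+v\cdot w)},\qquad
\prod_iz^i_{t_i}(x_i)\approx\frac{b}{\E_v\prod_iJ_{a_i}(v)} ,
\]
where we ignore the cells on which the last denominator has modulus less than $|b|/2$. Also $\chi^i_{t_i}\approx z^i_{t_i}J_a(0)$. It remains to replace the indicators of the cells by Lipschitz approximations.
\end{proof}

For $0\le s\le k-2$, let $\mathrm P(s)$ be the following statement. There is a dense subset of $\mc Q$ on which, for each side $i$,
\begin{equation}\label{eq:Ps}
R_i(g^i_{t_i}(x),x,x+t_i)\approx z^i_{t_i}(x)\,\nu^i_{t_i}(x).
\end{equation}
Here the $g^i_{t_i}:\ab\to X_i$ are polynomial of degree $s$, the $R_i$ are tests bounded by $\exp(\ell^{O(1)})$, and the $\nu^i$ are families of degree $k-2$ with $r=2$ and $|\nu^i_{t_i}|\approx1$. Lemma \ref{lem:start} gives $\mathrm P(k-2)$.

Assume $\mathrm P(s)$. The product of the left sides of \eqref{eq:Ps} around the cycle has modulus $\approx1$ and is $\approx$ a family of degree $k-2$. Use its conjugate as the test in Corollary \ref{cor:lower}. On a dense set of cycles we obtain
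\begin{equation}\label{eq:hol}
\prod_iR_i(y^i,x_i,x_{i+1})\approx h(y,\pi(\bx))\qquad\text{at }y=g_t(x).
\end{equation}
Here $h$ is 1-bounded and Lipschitz, and $g_t$ now denotes a polynomial map of degree $s$ into a product $X_0\times X_1\times\dots\times X_4$, whose component $y^i$ is $g^i_{t_i}(x_i)$ for $i\ge1$.

\begin{lemma}\label{lem:step}
For $s\ge1$, $\mathrm P(s)$ implies $\mathrm P(s-1)$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:split} to $g_t$ and the test $|\prod_iR_i-h|^2+\sum_i(|R_i|^2-1)^2$. We obtain a group $K$ such that \eqref{eq:hol} and $|R_i|\approx1$ hold at $y=\zeta g_t(x)$, for \emph{every} $\zeta=(\zeta_0,\dots,\zeta_4)\in K$.

We construct new data for side $1$, valid for a dense set of $t_1$. We first discard the $t_1$ lying in fewer than half the average number of cycles. Then the cycles whose first side lies in any dense set of the remaining $t_1$ are still dense. So the other sides can be treated afterwards in the same way, using the same $K$ and the same identity \eqref{eq:hol}.

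Let $K'=\{\zeta\in K:\zeta_2=\zeta_4=0\}$, let $K_1$ be its projection to $\T_{X_1}$, and let $\Omega$ be a finite $\eta$-dense subgroup of $K'$.

\smallskip
\emph{Step 1: rotation by $\Omega$ multiplies $R_1$ by a family.} For $i=1,3$ and $\zeta\in\Omega$, let $j_i(\zeta,x)$ be the phase of
\[
R_i(\zeta_ig^i_{t_i}(x),x,x+t_i)\,\ov{R_i(g^i_{t_i}(x),x,x+t_i)} .
\]
It depends on the cycle only through $t_i$. Compare \eqref{eq:hol} at $\zeta g_t(x)$ and at $g_t(x)$. Sides $2$ and $4$ cancel, leaving
\begin{equation}\label{eq:jj}
j_1(\zeta,x_1)\,j_3(\zeta,x_3)\approx h(\zeta g_t(x),\pi(\bx))\,\ov{h(g_t(x),\pi(\bx))} .
\end{equation}
Fix $t_3$ for which a dense set of pairs $(t_1,t_2)$ completes a cycle. Fix for the moment also $t_1$, such that $x_3-x_1$ still ranges over a dense set. Then $x_2,x_4$ are fixed translates of $x_1,x_3$, so the right side of \eqref{eq:jj} is a family for the pair $(x_1,x_3)$. By Proposition \ref{prop:factor}(ii), $j_3(\zeta,\cdot)$ is $\approx$ a function of one labelling of degree $k-1$, in $L^2(\Omega\times\ab)$.

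Now release $t_1$, and fix instead $t_4$ such that $t_1$ ranges over a dense set $B_1$. Then $x_3,x_4$ are fixed translates of $x_1$. So \eqref{eq:jj} shows that, for $t_1\in B_1$ and in $L^2(\Omega\times\ab)$, the functions $j_1(\zeta,\cdot)$ are $\approx$ families of degree $k-2$ for the pair $(x_1,x_2)$. Their polynomial maps do not depend on $\zeta$.

\smallskip
\emph{Step 2: rotation to a base point.} Partition $X_1/K_1$ and $X_1$ into cells of diameter at most $\eta$, as in (N5) for the average distribution of the $g^1_{t_1}$. Choose a point $y_a\in X_1$ above each cell $a$ of $X_1/K_1$. For $y\in X_1$ above the cell $a(y)$, choose $\zeta(y)\in\Omega$ such that $\zeta_1(y)y$ is within $O(\eta)$ of $y_{a(y)}$. We can make $\zeta(y)$ depend only on the two cells of $y$.

For uniformly random $\zeta^0\in\Omega$, the element $\zeta^0+\zeta(y)$ is uniform for every $y$. So by Step 1 there are $\zeta^0$ and a dense subset of $B_1$ on which
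\begin{equation}\label{eq:newR}
R_1\big(\zeta^0_1y_{a(y)},x,x+t_1\big),\qquad y=g^1_{t_1}(x),
\end{equation}
is $\approx$ the product of $z^1_{t_1}(x)$ with a family of degree $k-2$ and modulus $\approx1$.

\smallskip
\emph{Step 3: lowering the degree.} The function \eqref{eq:newR} involves $g^1_{t_1}$ only through the indicators of the cells $a$. Approximate these closely by $K_1$-invariant Lipschitz functions $\phi_a$ on $X_1$.

By (N3), an element of $K$ with small $\zeta_2,\zeta_4$ is close to $K'$. So by (N4), $\phi_a(y^1)$ is a Lipschitz function of $(Ky,y^2,y^4)$. Expand it in products, and apply Proposition \ref{prop:split}(b) to the $K$-invariant factors. On a dense set of the remaining cycles, $\phi_a(g^1_{t_1}(x))$ is then as close as we wish to a Lipschitz function of a polynomial map of degree $s-1$, of $\pi'(\bx)$ for some $\pi'$ of degree $k-1$, and of $g^2_{t_2}(x_2)$ and $g^4_{t_4}(x_4)$.

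Fix $t_2,t_4$ such that $t_1$ ranges over a dense set. Then $x_3,x_4$ are fixed translates of $x_2,x_1$, and the maps $g^2_{t_2},g^4_{t_4}$ can be absorbed into $\pi'$. So the $\phi_a(g^1_{t_1})$ are close to families of degree $s-1$ for the pair $(x_1,x_2)$, with common polynomial maps. We may take these to be nonnegative with sum at most $1$. Substituting them in \eqref{eq:newR} gives the new test for side $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:U}]
By Lemma \ref{lem:step}, $\mathrm P(0)$ holds, so the $R_i$ are kernels. Fix a suitable $t_4$ in \eqref{eq:hol}. For a dense set of $(t_1,t_2)$, of density $\kappa$ say, we obtain
\begin{equation}\label{eq:triangle}
R_1(x_1,x_2)\,\ov{G(u(x_1),u(x_2),u(x_3))}\approx\ov{R_2(x_2,x_3)R'(x_3,x_1)} .
\end{equation}
Here $u$ is a labelling of degree $k-1$, $|G|=1$, and $R'$ is the product of $R_3$ and $R_4$. Let $u_0,\gamma$ be given by Lemma \ref{lem:freeze} for $u$ and $\kappa^4/2$. Let $S$ be the dense set of $s$ with $\|\gamma(s)\|\le\eta$, so that $u_0(x+s-s')=u_0(x)$ for all but $\ve|\ab|$ points $x$ whenever $s,s'\in S$.

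Choose $x_0,x_2,x_2',x_3$ uniformly in $\ab$ and $x_1,x_1'$ uniformly in $x_0+S$. By Cauchy--Schwarz, with probability at least $\kappa^4$ all four triangles in $\{x_1,x_1'\}\times\{x_2,x_2'\}\times\{x_3\}$ have sides for which \eqref{eq:triangle} holds. Hence there is a dense set of rectangles with $x_1'-x_1\in S-S$, for each of which this happens for a set of $x_3-x_1$ of density at least $\kappa^4/2$.

In the alternating product of \eqref{eq:triangle} over the four triangles, the right sides cancel. Freeze $u(x_3)$ in the resulting relation. It follows that the kernel
\[
v(x,y)=R_1(x,y)\,\ov{G(u(x),u(y),u^*(x))}
\]
has a dense set of flat rectangles. Let $B$ be the set of first sides of our cycles, and let $U_t(x)$ be the phase of $v(x,x+t)$. This gives (U4). By \eqref{eq:Ps}, $U_t$ is $\approx$ the product of $z^1_t$ with a family of degree $k-2$ and modulus $\approx1$. This gives (U2). Finally, (U3) follows by applying Lemma \ref{lem:jets} to $z^1_t$ and fixing the parameter $p$.
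\end{proof}

\section{Integration}\label{sec:integrate}

In this section we show that the $U_t$ are essentially derivatives of one function.

\begin{proposition}\label{prop:psi}
There are a unimodular function $\psi$ on $\ab$, a nilsequence $\alpha$ of degree $k-1$ and unimodular constants $m_t$ such that, for $t$ in a dense subset of $B$,
\[
U_t(x)\approx m_t\,\Delta_t\psi(x)\,\alpha(x+t).
\]
Moreover, for every $w\in\ab$, the function $\Delta_w\psi$ is $\approx$ a nilsequence of degree $k-1$.
\end{proposition}

We identify $U_t$ with the operator $\phi\mapsto U_t(\cdot)\phi(\cdot+t)$, which has \emph{shift} $t$ and \emph{multiplier} $U_t$. For two operators with the same shift, $\approx$ refers to their multipliers. This relation is compatible with products and inverses. A rectangle is flat exactly when $U_{t_1}U_{t_2}^{-1}\approx U_{t_3}U_{t_4}^{-1}$. A \emph{word} in a set $B'$ is a product of at most six operators $U_tU_{t'}^{-1}$ with $t,t'\in B'$.

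\begin{lemma}\label{lem:words}
There is a dense set $B'\subset B$ in which every word of shift $0$ is $\approx$ a constant.
\end{lemma}

\begin{proof}
We begin with a Balog--Szemer\'edi--Gowers argument, following \cite{Tao}. It rests on a packing principle. Suppose that each operator in a collection is $\approx$ to a dense set of entries of a fixed list. Take a maximal subcollection whose sets of entries are disjoint. It has controlled cardinality, and every operator in the collection is $\approx$ one of its members. We call such a collection \emph{thin}.

By (U4) there are operators $V_d$ such that $U_tU_{t'}^{-1}\approx V_{t-t'}$ on the edges of a dense bipartite graph. By \cite[Corollary 6.20]{TV}, there is a dense set $A\subset B$ any two of whose elements are joined by a dense set of paths of length six. So $U_aU_{a'}^{-1}\approx V_{d_1}V_{d_2}^{-1}\cdots V_{d_6}^{-1}$ for a dense set of the tuples with alternating sum $a-a'$. Hence the operators $U_aU_{a'}^{-1}$ with $a,a'\in A$ and a given shift form a thin collection. By Cauchy--Schwarz, every dense subset of $A$ contains a dense set of flat rectangles.

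A flat rectangle gives $U_{t_3}^{-1}U_{t_1}\approx U_{t_4}^{-1}U_{t_2}$. So there are $a_0\in A$ and a dense set $B_0\subset A$ such that, for $t\in B_0$, the operator $Y_t=U_{a_0}^{-1}U_t$ is $\approx U_a^{-1}U_{a+t-a_0}$ for a dense set of $a$, with both indices in $A$. A word in $B_0$ has the form $U_{a_0}Y_{t_1}Y_{t_2}^{-1}\cdots Y_{t_{12}}^{-1}U_{a_0}^{-1}$. Substitute these representations and regroup. The word becomes a product of $13$ operators $U_aU_{a'}^{-1}$, for a dense set of the $13$-tuples of shifts with the given sum. So the words of shift $0$ form a thin collection. Let $e_1,\dots,e_M$ be multipliers representing it.

The function $w\mapsto\|\Delta_we_i-1\|_{L^2}$ is symmetric and subadditive, so it is at least half its maximum on at least half of $\ab$. Choosing $m=O(\log 2M)$ random elements $w_j$, we can arrange that for every $i$ this happens at some $w_j$.

Apply (U3) and Proposition \ref{prop:factor}(i) to the kernels $v(x+w_j,y+w_j)\ov{v(x,y)}$. On a dense set $B'\subset B_0$ we get $\Delta_{w_j}U_t(x)\approx\alpha_j(x)\alpha_j'(x+t)$ for all $j$. Thus translating the multiplier of a word in $B'$ by $w_j$ has approximately the effect of conjugating the word by $\alpha_j$. So words of shift $0$ are $\approx$ invariant under every $w_j$. By the choice of the $w_j$ they are $\approx$ invariant under all translations, and hence $\approx$ constant.
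\end{proof}

By Sanders's theorem \cite[Theorem 1.1]{San}, for every dense $A\subset\ab$ the set $2A-2A$ contains a dense proper coset progression
\[
P=H+\Big\{\sum_{i=1}^dn_ig_i:|n_i|\le N_i\Big\},\qquad d\le L^{O(1)}.
\]
Write $P_\theta$ for the progression with lengths $\theta N_i$. It is dense if $1/\theta$ is controlled. Translation by an element of $P_{\theta\eta}$ changes only a proportion $O(d\eta)$ of $P_\theta$.

Take such a $P$ inside $2B'-2B'$. For $s\in P$, choose a word $W_s$ in $B'$ with two factors and shift $s$. By Lemma \ref{lem:words} there are unimodular constants $b(s,s')$ with
\begin{equation}\label{eq:proj}
W_sW_{s'}\approx b(s,s')W_{s+s'}\qquad(s,s',s+s'\in P).
\end{equation}
Also $U_tU_{t_0}^{-1}$ is $\approx$ a constant multiple of $W_{t-t_0}$ whenever $t,t_0\in B'$ and $t-t_0\in P$. The next lemma is a version of the symmetry argument of \cite{GTU3}.

\begin{lemma}\label{lem:commute}
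There is a dense proper coset progression $P'\subset P_{1/2}$, of rank $L^{O(1)}$, such that $W_sW_{s'}\approx W_{s'}W_s$ for all $s,s'\in P'$.
\end{lemma}

\begin{proof}
We first improve the accuracy of $b$. By associativity,
\[
b(s',s'')\,\ov{b(s+s',s'')}\,b(s,s'+s'')\,\ov{b(s,s')}=e(\tau(s,s',s''))
\]
for arguments in $P_{1/3}$, with $\tau$ real and $\tau\approx0$. Being small, $\tau$ satisfies the 3-cocycle identity exactly. Put $b'(s,s')=b(s,s')\,e(-\E_{y\in P_{1/8}}\tau(y,s,s'))$, so that $b'\approx b$. Averaging the 3-cocycle identity over its first variable shows that $b'$ satisfies the 2-cocycle identity on $P_{20\theta}$ with error $O(d\theta)$. We choose $\theta$ below. The letters $c_1,c_2,\dots$ denote positive quantities with controlled reciprocals that do not depend on $\theta$.

Choose $t_0\in B'$ such that $S=(B'-t_0)\cap P_\theta$ has at least $c_1|P_\theta|$ elements. For $s\in S$, the multiplier of $W_s$ is $\approx$ a constant times $v(x,x+s+t_0)\ov{U_{t_0}(x+s)}$. By \eqref{eq:proj} we have $b(y,s)\approx W_y(x)W_s(x+y)\ov{W_{y+s}(x)}$. Fix a typical $x$ and expand the kernel $v$. We obtain 1-bounded functions $\alpha_i$, with $\alpha_3$ supported on $P_{2\theta}$, such that
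\[
\big|\E_{y,s\in P_\theta}\,b'(y,s)\alpha_1(y)\alpha_2(s)\alpha_3(y+s)\big|\ge c_2 .
\]
Apply Cauchy--Schwarz in $s$, duplicating $y$, and extend the sum over $s$ by positivity. Put $z=y+y'+s$ and $\kappa(y',y)=b'(y',y)\ov{b'(y,y')}$. The cocycle identity gives
\[
b'(y,s)\ov{b'(y',s)}=\kappa(y',y)\,b'(y,z-y)\,\ov{b'(y',z-y')}+O(d\theta).
\]
Fixing $z$, we find $|\E_{y,y'\in P_\theta}\kappa(y',y)\alpha_4(y)\alpha_5(y')|\ge c_3$ if $\theta$ is small enough.

The function $\kappa$ is multiplicative in each variable up to $O(d\theta)$. So a further Cauchy--Schwarz gives a dense set $D\subset P_{2\theta}$ with $|\E_{y'\in P_\theta}\kappa(y',y)|\ge c_4$ for $y\in D$. Translating $y'$, we get $|\kappa(s,y)-1|\le\ve$ for $y\in D$ and $s\in P_{\theta^2}$, again if $\theta$ is small enough. Let $D'$ be a dense part of $D$ lying in a translate of $P_{\theta^2/4}$, and take $P'\subset2D'-2D'$.
\end{proof}

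\begin{proof}[Proof of Proposition \ref{prop:psi}]
Let $H,g_i,N_i,d$ now refer to $P'$, and put $N_i'=\lfloor N_i/10\rfloor+1$. Let $\iota$ be the natural bijection from $\ab'=H\times\prod_i\mb Z/N_i'\mb Z$ to the box $I=H+\{\sum n_ig_i:0\le n_i<N_i'\}$. For $y,s\in\ab'$, let $\epsilon_i\in\{0,1\}$ be the carries in the addition of $y$ and $s$. Define unimodular constants $c(y,s)$ by
\[
W_{\iota y}W_{\iota s}\approx c(y,s)\,W_{\iota(y+s)}\prod_iW_{N_i'g_i}^{\epsilon_i}.
\]
By Lemma \ref{lem:commute}, $c$ is symmetric and satisfies the cocycle identity, up to uniform errors $\approx0$. The averaging used above, now over the group $\ab'$, corrects it to an exact cocycle. The commutator of this cocycle is a bicharacter close to $1$, hence trivial. A symmetric cocycle with values in the divisible group $S^1$ is a coboundary.

Let $s\in P'_\ve$. If $y$ and $y+s$ both lie in $I$, the carries in the corresponding addition in $\ab'$ depend only on $s$. So there are unimodular functions $m,m'$ with $b(y,s)\approx m'(s)\,m(y+s)\ov{m(y)}$ for all such $y,s$.

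Order $\ab$ at random. For $x\in\ab$, let $o(x)$ be the first point with $x-o(x)\in I$, and put
\[
\psi(x)=m(x-o(x))\,W_{x-o(x)}(o(x)).
\]
The point $x-o(x)$ is uniform in $I$, and $o(x+s)=o(x)$ with probability $1-O(d\ve)$. So \eqref{eq:proj} gives $W_s(x)\approx m'(s)\Delta_s\psi(x)$ on average over the ordering.

Choose $t_0\in B'$ such that $B'\cap(t_0+P'_\ve)$ is dense. For some ordering and half of the $t$ in this set,
\begin{equation}\label{eq:rankone}
U_t(x)\approx m_t\,\ov{\psi(x)}\,\psi'(x+t),\qquad\text{where }\psi'(y)=\psi(y-t_0)U_{t_0}(y-t_0).
\end{equation}
For any $w$, this gives $\Delta_wU_t(x)\approx\ov{\Delta_w\psi(x)}\,\Delta_w\psi'(x+t)$. By (U3) and Proposition \ref{prop:factor}(ii), $\Delta_w\psi$ is $\approx$ a nilsequence of degree $k-1$, with bounds uniform in $w$. Taking $w=-t_0$ and using (U2), we see that $\psi'\ov\psi$ is $\approx$ a nilsequence $\alpha$ of degree $k-1$. Substitute this in \eqref{eq:rankone}.
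\end{proof}

\section{The derivative of order $k+1$}\label{sec:top}

Put $n=k+1$. Let $\cu^n(\ab)$ be the group of cubes $q(v)=x+v\cdot h$, $v\in\db n$. We write $\partial\psi(q)=\prod_v\mc C^{|v|}\psi(q(v))$, where $\mc C$ is complex conjugation. For functions with values in $\T$ or $\mb R$, the symbol $\partial$ denotes the corresponding alternating sum. Call a function on $\cu^n(\ab)$ a \emph{vertex nilsequence} if it has the form $\rho(g\circ q)$, with $g:\ab\to X$ polynomial of degree $k-1$ and $\rho$ 1-bounded and Lipschitz on $X^{\db n}$.

\begin{proposition}\label{prop:top}
The function $\partial\psi$ is $\approx$ a vertex nilsequence.
\end{proposition}

\begin{proof}
By (U1), (U2) and (U4), $|\E_x(vV)(x,x+t)\nu_t(x)|$ is large. On a dense subset of the set given by Proposition \ref{prop:psi}, Corollary \ref{cor:lower} lets us replace $\nu$ here by a family of degree $0$. Now use Proposition \ref{prop:psi}, the description of $V$ and Lemma \ref{lem:converse}. We obtain a family $\nu'$ of degree $0$, defined for all $t\in\ab$, and a large number $\beta$, such that
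\[
A(t):=\|\Delta_t\psi\cdot\nu'_t\|_{U^k}^{2^k}\ge\beta\quad\text{on a dense set of }t .
\]
Let $C_t$ be the set of cubes with $h_1=t$, which is a coset of $C_0$. Then $A(t)=\E_{C_t}G\,\partial\psi$ for a vertex nilsequence $G$, and $A(t)\ge0$ for every $t$.

Take $m\le L^{O(1)}$ cubes, and let $\mc W$ be the multiset of their subset sums. For $w\in\mc W$, the function $\Delta_w\partial\psi$ is a product of $O(m)$ translated derivatives of $\psi$, evaluated at vertices. Only $O(m)$ different derivatives occur as $w$ varies. So Proposition \ref{prop:psi} and Lemma \ref{lem:jets} give vertex nilsequences $\rho_w$, \emph{with a common polynomial map}, such that
\begin{equation}\label{eq:known}
\Delta_w\partial\psi\approx\rho_w\quad\text{on each }C_t,\text{ for each }w\in\mc W.
\end{equation}
Here we used that each vertex is uniformly distributed on $C_t$.

Apply Lemma \ref{lem:sample} in $C_0$, and then \eqref{eq:known}. Outside a set of $t$ of density $\eta$,
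\[
A(t)^2\approx\E_{C_t}\E_{w\in\mc W}\Delta_w(G\,\partial\psi)\approx\E_{C_t}G_1,\qquad\text{where }G_1=\E_{w\in\mc W}\,\rho_w\Delta_wG .
\]
Sampling $G_1$ in the same way, we see that the function sending $q\in C_t$ to $\E_{C_t}G_1$ is within $\eta$ in $L^2$ of a vertex nilsequence. Let $\varpi(t)\in[0,1]$ be a Lipschitz cutoff of $\mathrm{Re}\,\E_{C_t}G_1$, equal to $0$ below $\beta^2/4$ and to $1$ above $\beta^2/2$. As a function on cubes, $\varpi$ is within $O(\eta\beta^{-2})$ of a vertex nilsequence. Its mean is at least half the density of $\{t:A(t)\ge\beta\}$, which does not depend on $\eta$. For small $\eta$, it follows that
\[
\beta':=\E\,\varpi G\,\partial\psi=\E_t\varpi(t)A(t)\ge\tfrac\beta4\,\E\varpi .
\]

Finally, apply Lemma \ref{lem:sample} in $\cu^n(\ab)$, with a new $\mc W$, to get $\beta'^{-1}\E_{w\in\mc W}(\varpi G\,\partial\psi)(q+w)\approx1$. Multiply by $\ov{\partial\psi(q)}$ and use \eqref{eq:known}. Since $\varpi$ is constant on each $C_t$, the error in $L^1$ is at most $\ve^c\,\E\varpi/\beta'\approx0$. Thus
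\[
\ov{\partial\psi(q)}\approx\beta'^{-1}\E_{w\in\mc W}(\varpi G)(q+w)\rho_w(q)
\]
in $L^1$. Replace $\varpi$ by its approximation and truncate the right side to the unit disc.
\end{proof}

\section{From cocycles to nilsequences}\label{sec:nilspace}

The last step is the following result.

\begin{theorem}\label{thm:99}
Let $\psi$ be a unimodular function on $\ab$ such that $\partial\psi$ is $\approx$ a vertex nilsequence on $\cu^{k+1}(\ab)$. Then $\psi$ is $\approx$ a 1-bounded function that is a sum of a controlled number of nilsequences of degree $k$.
\end{theorem}

We shall transfer $\partial\psi$ to a compact nilspace, correct it there to an exact cocycle, and split this cocycle on a free cover. We use the terminology of \cite{ACS,Can}.

\subsection{Stability of cocycles}
Let $Y$ be a compact nilspace. A random cube $Q$ with prescribed restriction to a set $B$ is chosen level by level. At level $j$ it is uniform in a torsor under the group of polynomial maps of degree $j$, with values in the $j$-th structure group, that vanish on $B$. If $B=\{0\}$ and $Q(0)=y$, we say that $Q$ is \emph{rooted} at $y$.

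Suppose that every polynomial map vanishing on $A\cap B$ agrees on $A$ with one of the same degree that vanishes on $B$. Then the law of $Q|_A$ given $Q|_B$ is the Haar measure given $Q|_{A\cap B}$ \cite[\S2.2]{Can}. This condition holds in two situations, which cover all claims about distributions below:
\begin{itemize}
\item an integer affine map fixes $A$ pointwise and sends $B$ into $A\cap B$;
\item one of $A,B$ is a point, and an integer affine function equals $1$ on $A$ and $0$ on $B$.
\end{itemize}
In particular, a subcube of a rooted cube that avoids the root is Haar distributed.

We regard a product of finite sets $S_1\times\dots\times S_n$ as a subset of a discrete cube, by identifying each $S_i$ with the vertices $0,e_1,e_2,\dots$ of a simplex. A \emph{tricube} $T$ over $q\in\cu^n(Y)$ is an extension of $q$ to $\{0,1,*\}^n$. For $v\in\db n$, let $T_v$ be its subcube from $v$ to $(*,\dots,*)$. If $T$ is random, then $T_v$ is a random cube rooted at $q(v)$. For a function $\varrho$ on $\cu^n(Y)$, put
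\[
D\varrho(T)=\sum_v(-1)^{|v|}\varrho(T_v).
\]
A \emph{cocycle} is a Borel function on $\cu^n(Y)$ that is invariant under permutations of coordinates, changes sign under reflections, and is additive under concatenation. It satisfies $D\varrho(T)=\varrho(q)$. For a $2n$-cube $Q$, put
\[
\tau(Q)=\sum_{v\in\db n\setminus\{0\}}(-1)^{|v|}\big(\varrho(Q(v,\cdot))-\varrho(Q(\cdot,v))\big).
\]
All the subcubes here avoid the root. For a cocycle, $\tau(Q)=\varrho(Q(\cdot,0))-\varrho(Q(0,\cdot))$.

The first lemma is standard (compare \cite[\S4]{CS}), and holds in any bounded dimension $n$.

\begin{lemma}\label{lem:rigid}
If a $\T$-valued cocycle satisfies $\E\|\varrho\|\le\theta$, with $\theta$ below a small constant, then $\varrho=\partial\phi$ for a Borel function $\phi$ with $\E\|\phi\|=O(\theta)$.
\end{lemma}

\begin{proof}
For every $y$ and a random $Q$ rooted at $y$, we have $\E\|\tau(Q)\|=O(\theta)$. The cubes $Q(\cdot,0)$ and $Q(0,\cdot)$ are independent. So on cubes rooted at $y$, the function $\varrho$ has mean distance $O(\theta)$ from a constant $\phi_0(y)$. Random tricubes now give $\|\varrho-\partial\phi_0\|=O(\theta)$ everywhere. So $\varrho-\partial\phi_0$ lifts to a small real cocycle. By tricubes again, this is $\partial$ of its mean over rooted cubes.
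\end{proof}

A \emph{relation} is a formal sum $\sum_j\pm\iota_j$ of $O(1)$ injective discrete-cube morphisms $\db n\to\db{3n}$ such that $\sum_j\pm\sum_v(-1)^{|v|}[\iota_j(v)]=0$. We say that $\varrho$ \emph{respects} it on a random $3n$-cube $Q$ if $\E\|\sum_j\pm\varrho(Q\circ\iota_j)\|\approx0$.

\begin{lemma}\label{lem:correct}
Suppose that a Borel function $\varrho:\cu^n(Y)\to\T$ respects all relations on a Haar random cube. Then there is a cocycle $\varrho'$ with the following property. Let $q\in\cu^n(Y)$, and suppose that $\varrho$ respects all relations on cubes rooted at each vertex of $q$. Then $D\varrho(T)\approx\varrho'(q)$ for a random tricube $T$ over $q$.
\end{lemma}

\begin{proof}
Fix any $y\in Y$, and let $Q$ be rooted at $y$. Extend $Q$ at random to a cube $\wt Q$ on $\db{3n}\times\db n$.

We claim that $\varrho$ respects on $Q$ every relation that avoids the root. The $2n$-cube $(v,w)\mapsto\wt Q(\iota_j(v),w)$ is Haar distributed, so
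\[
\sum_w(-1)^{|w|}\varrho\big(\wt Q(\iota_j(\cdot),w)\big)\approx\sum_v(-1)^{|v|}\varrho\big(\wt Q(\iota_j(v),\cdot)\big).
\]
Sum over $j$ with signs. The right sides cancel. On the left, the terms with a given $w\ne0$ have sum $\approx0$, because $\wt Q(\cdot,w)$ is Haar distributed. The terms with $w=0$ give the claim.

Split the coordinates of $Q$ into three blocks of $n$. These give rooted $n$-cubes $q_1,q_2,q_3$ and rooted $2n$-cubes $Q_{12},Q_{23},Q_{13}$. By the claim, $\tau(Q_{12})+\tau(Q_{23})\approx\tau(Q_{13})$. The three $2n$-cubes are independent given $q_1,q_2,q_3$. So $\tau(Q_{12})$ is $\approx$ a function of $(q_1,q_2)$. Fixing a typical $q_3$, we obtain a function $\kappa$ on the cubes rooted at $y$ with
\begin{equation}\label{eq:kappa}
\tau(Q_{12})\approx\kappa(q_1)-\kappa(q_2).
\end{equation}
Add a constant to $\kappa$ so as to nearly minimize its mean distance from $\varrho$. These choices can be made in a Borel way, so $\kappa$ is a Borel function on $\cu^n(Y)$. If $\varrho$ respects all relations at $y$, then $\kappa\approx\varrho$ on the cubes rooted at $y$.

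Consider a relation in which each $\iota_j$ either avoids $0$ or sends $0$ to $0$. It is respected on $Q$, for every $y$, provided we use $\kappa$ on the subcubes of the second kind. Indeed, by \eqref{eq:kappa} we can replace each such term by $\kappa(\wt Q(0,\cdot))$ plus a value of $\tau$. The terms $\kappa(\wt Q(0,\cdot))$ cancel, and what remains is a relation that avoids the root. We only use this for relations inside $\db{2n}$, so the resulting relation lies in $\db{3n}$.

Now let $q$ be any cube, and extend it at random to $\{0,1,*,*'\}^n$. This gives two independent tricubes $T,T'$ over $q$. Change $*$ to $*'$ one coordinate at a time. The previous paragraph, applied at the root $q(v)$, gives $\kappa(T_v)-\kappa(T'_v)\approx\sum_i\varrho(S_{v,i})$. Here $S_{v,i}$ is a subcube whose $i$-th edge joins $*'$ to $*$, and it does not depend on $v_i$. Hence $D\kappa(T)\approx D\kappa(T')$. So $D\kappa(T)$ is concentrated near a value $\varrho''(q)$.

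The sums $D\kappa$ are additive under concatenation when the three tricubes share the point $*$. They change sign under reflections, and are $\approx$ invariant under permutations. So $\varrho''$ satisfies the cocycle axioms up to $\ve^c$, \emph{uniformly}. Consequently $D\varrho''(T)$ is within $O(\ve^c)$ of $\varrho''(q)$ for every $T$. Its mean over $T$ and over the permutations of the coordinates is therefore well defined. This mean $\varrho'(q)$ satisfies the axioms exactly, for the reasons just given.
\end{proof}

\subsection{An equidistributed model}
The cubes of $N$ are the restrictions to $\db n$ of weighted polynomial maps.

\begin{defn}
A \emph{model} in $X=N/\Gamma$ is a subset $Y=\varphi(\mc F)/\Gamma$ of the following kind. The group $\mc F\le\mb R^D$ is defined by requiring some coordinates to be integers. The \emph{chart} $\varphi:\mb R^D\to N$ and its inverse are weighted polynomial maps with controlled real coefficients, and $\varphi(\mc F)\Gamma=\varphi(\mc F)$.
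\end{defn}

With the cubes inherited from $X$, the set $Y$ is a compact nilspace. It is the quotient of the free nilspace $\mc F$ by $\Gamma$ \cite[\S5]{CGSfree}.

\begin{lemma}\label{lem:lip}
Let $\Phi$ be a bounded function on cubes of $\mc F$ of some bounded dimension. Suppose that it is Lipschitz on controlled balls, and invariant under the cubes of $\Gamma$ that are trivial on a given face. Then its Haar mean over the cubes with restriction $q$ to this face is Lipschitz in the real coordinates of $q$, on controlled balls.
\end{lemma}

\begin{proof}
These cubes form a coset $q+\mc A$, where $\mc A$ is the abelian group of cubes of $\mc F$ vanishing on the face. The cubes of $\Gamma$ act on it by triangular maps, which preserve the Haar measure of $\mc A$. Take a Lipschitz weight $\omega$ of controlled support whose translates under this action sum to $1$. The mean is $\int_{\mc A}(\Phi\omega)(q+a)\,da\big/\int_{\mc A}\omega(q+a)\,da$. Both integrals are Lipschitz in $q$, and the second has controlled reciprocal.
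\end{proof}

\begin{proposition}\label{prop:model}
Let $g:\ab\to X$ be polynomial of degree $s\le k-1$, and let $M$ be controlled. There are a polynomial map $g':\ab\to X'$ of degree $s$, a map $\mathrm{pr}:X'\to X$ with $\mathrm{pr}\circ g'=g$, and a model $Y\subset X'$ containing $g'(\ab)$, with the following properties. The map $\mathrm{pr}$ is induced by a coordinate projection that is a homomorphism. For every 1-bounded $M$-Lipschitz $\Phi$ on $X^{\db{3n}}$ and every face $\db l\subset\db{3n}$, possibly empty,
\[
\E_{q\in\cu^l(\ab)}\Big|\E\big[\Phi(g\circ Q)\big]-\E\big[\Phi(\mathrm{pr}\circ Q')\big]\Big|\le1/M ,
\]
where $Q$ is a random extension of $q$ in $\ab$, and $Q'$ is a random extension of $g'\circ q$ in $Y$.
\end{proposition}

Only functions on the original $X$ are tested. This is what allows a single step for each degree.

\begin{proof}
We use induction on $s$, the case $s=0$ being trivial.

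\smallskip
\emph{Step 1: the top structure group.} Let $M_1$ be a sufficiently big controlled number. Let $\Lambda$ be generated by the $\lambda$ with $|\lambda|\le M_1$ for which some vertical character of $g$, of frequency $\lambda$ and size $M_1$, has correlation at least $1/M_1$ with a nilsequence of degree $s-1$ and size $M_1$. Put $K=\Lambda^\perp$. Let $\mc D$ be the group of polynomial maps $\db{3n}\to K$ of degree $s$ that vanish on the face, and let $\Phi_{\mc D}$ be the average of $\Phi$ over $\mc D$. We claim that replacing $\Phi$ by $\Phi_{\mc D}$ changes $\E[\Phi(g\circ Q)]$ by at most $1/4M$, on average over $q$.

Expand $\Phi$ in products $\prod_vF_v(y_v)$ of vertical characters with frequencies $\lambda_v$, and consider a product that is not $\mc D$-invariant. The group $\mc D$ is generated by monomials. So there is a set $I$ of at most $s$ coordinates such that $\Sigma=\{v:v_i=1\text{ for }i\in I\}$ is disjoint from the face, and $\lambda=\sum_{v\in\Sigma}\lambda_v\notin\Lambda$.

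Write $Q(v)=x+v\cdot h$, and introduce $s$ new variables in $\ab$. Add one of them to each $h_i$ with $i\in I$, and add the others to $x$. The vertices in $\Sigma$ move by the sum of all $s$ variables. Every other vertex is independent of some variable, and so is $q$. By Cauchy--Schwarz, the contribution of our product is at most $\E_Q\|G_Q\|_{U^s}$, where $G_Q(y)=\prod_{v\in\Sigma}F_v(g(Q(v)+y))$.

By (N2) and Lemma \ref{lem:jets}, $G_Q$ is a sum of vertical characters of frequency $\lambda$ multiplied by nilsequences of degree $s-1$. Since $\lambda\notin\Lambda$, the inverse theorem for $U^s$ makes $\|G_Q\|_{U^s}$ as small as required once $M_1$ is big enough. This proves the claim.

\smallskip
\emph{Step 2: approximate equations.} Enlarge $X$ by the nilmanifolds of degree $s-1$ belonging to $L^{O(1)}$ generators of $\Lambda$, and pass to jets $\wh g:\ab\to\wh X$. The proof of Proposition \ref{prop:split}(b) shows that any $K$-invariant function $F$ of $g$, with a prescribed Lipschitz constant, is as close as we wish to a Lipschitz function $F^\flat$ on $\wh X/\T_X$.

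Let $\lambda_1,\dots,\lambda_J$ be a controlled basis of $\Lambda$. Put $E_j=\sum_aF_a\ov{F_a^\flat}$, truncated to the unit disc, with $F_a$ as in (N2) for $\lambda_j$. This is a vertical character on $\wh X$ of frequency $\lambda_j$. We can ensure that $\E|E_j\circ\wh g-1|\le\eta$, with $\eta$ small in terms of $M$, $\Lambda$ and the original $X$.

Consider the cubes of $\wh X$ on whose vertices all $E_j$ are within $\eta^{1/4}$ of $1$. If two of them agree on the face and modulo $\T_X$, then by (N3) they differ by nearly an element of $\mc D$. So by (N4), on these cubes, $\Phi_{\mc D}$ is within $1/10M$ of a Lipschitz function $\Phi^\flat$ of the face and of the cube modulo $\T_X$.

Apply the inductive hypothesis to $\wh g$ modulo $\T_X$, with a sufficiently big parameter. We obtain a model $Y^-=\varphi^-(\mc F^-)/\Gamma^-$ in some $X^-$. Let $X'$ be the fibre product of $\wh X$ and $X^-$ over $\wh X/\T_X$, and let $g':\ab\to X'$ be the resulting map. The coordinates of $X'$ are those of $X^-$ together with the coordinates $z$ of weight $s$.

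\smallskip
\emph{Step 3: exact equations.} On $(s+1)$-cubes, $\partial E_j$ depends only on the cube modulo $\T_X$. So by the inductive hypothesis it has mean distance $O(\eta)$ from $1$ on $Y^-$. Apply Lemma \ref{lem:rigid} to $\partial$ of the phase of $E_j$, chosen equivariantly where $E_j$ vanishes. We obtain a unimodular Borel vertical character $E_j'$ over $Y^-$, with $\partial E_j'=1$ on all $(s+1)$-cubes and $\E|E_j'-E_j|=O(\eta)$.

For $y$ over $Y^-$, let $\wt E_j(y)$ be the mean of $\prod_{v\ne0}\mc C^{|v|+1}E_j(Q(v))$ over the $(s+1)$-cubes rooted at $y$. The vertices other than the root are Haar distributed, so $|\wt E_j-E_j'|=O(\eta)$ everywhere. This has two consequences.

First, the inductive hypothesis for the face $\db0$ shows that $\wt E_j\circ g'$, and hence $E_j'\circ g'$, has mean distance $O(\eta)$ from $1$. Now $E_j'\circ g'$ is a polynomial phase. Each of its values is an alternating product of typical values, so it is uniformly close to $1$. It therefore lifts to a real polynomial on a finite group, and is constant. We normalize $E_j'$ so that this constant is $1$.

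Second, write $E_j'(\varphi^-(y),z)=e(\lambda_j\cdot z-\sigma_j(y))$. Then $\sigma_j$ is a Borel polynomial of degree $s$ on $\mc F^-$. It is thus continuous, and is the reduction modulo $1$ of a real polynomial of weighted degree $s$ \cite[\S3]{CGSfree}. By Lemma \ref{lem:lip}, $\wt E_j$ is Lipschitz. So for bounded values of the integer coordinates, $\sigma_j$ oscillates by at most $\frac1{10}$ when the real coordinates range over a box about $0$ whose side has controlled reciprocal. By interpolation, the coefficients of $\sigma_j$ involving a real coordinate are controlled. The others can be reduced modulo $1$ in the binomial basis.

Let $Y$ be the set of points over $Y^-$ at which all $E_j'$ equal $1$. It contains $g'(\ab)$. Use as new coordinates $y$, the numbers $\lambda_j\cdot z-\sigma_j(y)$, and suitable coordinates of $z$. This exhibits $Y$ as a model, with top structure group $K$.

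\smallskip
\emph{Step 4: equidistribution.} The law of $Q'$ is $\mc D$-invariant, so $\Phi$ can be replaced by $\Phi_{\mc D}$ for $Q'$ as well. On average over $q$, all $E_j$ have mean distance $O(\eta)$ from $1$ at the vertices of both $g'\circ Q$ and $Q'$. So we can replace $\Phi_{\mc D}$ by $\Phi^\flat$ in both means. Restrict the first argument of $\Phi^\flat$ to a net of controlled cardinality, and apply the inductive hypothesis for each point of the net.
\end{proof}

\subsection{Constructing the nilsequences}
We need two more lemmas. The first is an estimate of Whitney type.

\begin{lemma}\label{lem:whitney}
Give $\mb R^d$ weights, where $d\le L^{O(1)}$, and let $1/r$ be controlled. Let $\sigma:[-r,r]^d\to\T$ be Borel, with $\|\partial\sigma(q)\|\le\ve^c$ for every $n$-cube $q$ in this box. Then there is a real polynomial $p$ of weighted degree at most $k$ with $\|\sigma-p\|=O(\ve^c)$ on $[-r',r']^d$, where $1/r'$ is controlled.
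\end{lemma}

\begin{proof}
Let $\mu$ be the law of a sum of $n+1$ independent uniform points of $[-r_0,r_0]^d$, where $r_0=r/10n^2$. Let $h_1,\dots,h_n$ be independent with law $\mu$. On $[-r/2,r/2]^d$, the function $y\mapsto\E_h\,e\big(-\sum_{v\ne0}(-1)^{|v|}\sigma(y+v\cdot h)\big)$ is continuous and within $O(\ve^c)$ of $e(\sigma)$. So $\sigma$ has there a real lift within $O(\ve^c)$ of a continuous function. The set of cubes in this box is convex and contains the constant cubes. Hence the lift, which we also call $\sigma$, satisfies $|\partial\sigma|\le\ve^c$.

It follows that on $[-r/4,r/4]^d$ the function $\sigma$ is within $\ve^c$ of $\sigma_1=-\sum_{j=1}^n(-1)^j\binom nj\,\sigma*\mu^{*j}$. A partial derivative of $\sigma_1$ of order $j\le n$ is a controlled combination of averages of $j$-fold differences of $\sigma$, with steps $a_1,\dots,a_j$ along the corresponding axes.

Suppose that the weights of these axes sum to at least $n$. Partition $\{1,\dots,n\}$ into nonempty sets $I_1,\dots,I_j$ whose cardinalities are at most these weights. The difference is then $\pm\partial\sigma(q)$ for the cube $q(v)=y+\sum_ia_i\prod_{l\in I_i}v_l$. So the derivative is controlled. Let $p$ consist of the terms of weight at most $k$ in the Taylor expansion of $\sigma_1$ at $0$. The other terms and the remainder are bounded by a controlled multiple of $r'$.
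\end{proof}

\begin{lemma}\label{lem:cover}
Let $g:\ab\to N/\Gamma$ be polynomial of degree $k-1$, and let $\wt\ab=\{(x,y)\in\ab\times N:g(x)=y\Gamma\}$, with the cubes inherited from $\ab\times N$. Let $P:\wt\ab\to\T$ satisfy $\partial P=0$ on $(k+1)$-cubes. Let $\phi\ge0$ be Lipschitz on $N$, supported in a controlled ball, with $\sum_{\gamma\in\Gamma}\phi(y\gamma)\le1$. Then $x\mapsto\sum_{y:(x,y)\in\wt\ab}\phi(y)e(P(x,y))$ is a nilsequence of degree $k$.
\end{lemma}

\begin{proof}
Lift $g$ to $\wt g:\mb Z^r\to N$. The function $(x,\gamma)\mapsto P(x,\wt g(x)\gamma)$ is a polynomial of weighted degree $k$ on $\mb Z^r\times\Gamma$. So it equals $\sum_\alpha c_\alpha(x)\binom\gamma\alpha$ modulo $1$, where $c_\alpha$ is a real polynomial of degree at most $k-\mathrm{wt}(\alpha)$.

If $\mathrm{wt}(\alpha)=k$, then $c_\alpha$ is a constant, which we take in $[0,1)$. Subtract $\sum_{\mathrm{wt}(\alpha)=k}c_\alpha\binom y\alpha$ from $P(x,y)$, and absorb the corresponding phase into $\phi$. We may thus assume that these coefficients vanish.

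Let $\mc M$ be the space of real polynomials on $N$ of weighted degree less than $k$, and give the coefficient of $\binom y\alpha$ the weight $k-\mathrm{wt}(\alpha)$. The law
\[
(y,m)(y',m')=\big(yy',\ m(y'\,\cdot)+m'\big)
\]
makes $N\times\mc M$ a group as in Definition \ref{def:nil}, of degree $k$ and controlled size. For $(x,y)\in\wt\ab$, choose $m\in\mc M$ with $m(\gamma)=P(x,y\gamma)$ modulo $1$ for all $\gamma\in\Gamma$. The class of $(y,m)$ modulo the lattice depends only on $x$, and the degree bounds on the $c_\alpha$ show that it is polynomial in $x$. Compose this map with the Lipschitz function $\sum_\gamma\phi(y\gamma)e(m(\gamma))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:99}]
Write $\partial\psi(q)\approx\rho(g\circ q)$. Apply Proposition \ref{prop:model} to $g$ with $M$ sufficiently big. View $\rho$ as a function on $\cu^n(Y)$, and let $e(\varrho)$ be its phase.

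For each relation, consider the Lipschitz function $|\prod_j\rho(Q\circ\iota_j)^{\pm}-1|$, where a minus sign denotes conjugation. On $\ab$ its mean is $\approx0$, because $\partial\psi$ satisfies the relation exactly. Call $y\in Y$ \emph{good} if all these functions have mean at most $\ve^c$ over the cubes rooted at $y$. By Proposition \ref{prop:model}, $\varrho$ satisfies the hypothesis of Lemma \ref{lem:correct}, and for suitable $c$ the point $g'(x)$ is good for all but $\ve^c|\ab|$ values of $x$.

Let $\varrho'$ be the resulting cocycle. For every cube $q$ with good vertices,
\begin{equation}\label{eq:Theta}
e(\varrho'(q))\approx\Theta(q):=\E_T\prod_v\mc C^{|v|}\rho(T_v),
\end{equation}
where $T$ is a random tricube over $q$. Proposition \ref{prop:model} for the face $\db n$ gives $\Theta(g'\circ q)\approx\partial\psi(q)$ on $\cu^n(\ab)$. So the cocycles $e(\varrho'(g'\circ q))$ and $\partial\psi(q)$ are close. By Lemma \ref{lem:rigid} on $\ab$, there is $\Psi:\ab\to\T$ with
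\[
e(\Psi)\approx\psi,\qquad\partial\Psi(q)=\varrho'(g'\circ q)\quad\text{for all }q\in\cu^n(\ab).
\]

The Borel cocycle $\varrho'$ defines a compact nilspace that is an extension of $Y$ of degree $k$ by $\T$ \cite[\S2.3]{Can}. Every continuous extension of degree $k$ of a free nilspace of step at most $k$ by an abelian Lie group splits \cite[Theorem 4.1]{CGSfree}. Apply this to the pullback of our extension to $\mc F$. We obtain a Borel function $\sigma:\mc F\to\T$ with $\partial\sigma=\varrho'$.

Let $y_0\in\mc F$ lie in a controlled ball and above a good point. Consider a box about $y_0$ in the real coordinates, of sufficiently small side $\eta$. By Lemma \ref{lem:lip}, all its points are good (with $c$ halved), and $\Theta$ varies by at most $\ve$ on its cubes. A cocycle vanishes on constant cubes. So \eqref{eq:Theta} shows that $\partial\sigma$ is uniformly $\approx0$ on the cubes of this box. Lemma \ref{lem:whitney} gives a polynomial $p$ close to $\sigma$ on a smaller box. Identify $\mc F$ with $\varphi(\mc F)$, and put
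\[
P(x,y)=\Psi(x)-\sigma(y)+p(y).
\]
Then $\partial P=0$ on the cubes of the cover $\wt\ab$ defined by $g'$. Moreover, $P(x,y)$ is uniformly $\approx\Psi(x)$ when $y$ lies in the smaller box.

Finally, take a controlled number of Lipschitz functions $\phi_a\ge0$ on the group underlying $X'$, with sufficiently small supports inside a controlled ball, such that $\sum_a\sum_\gamma\phi_a(y\gamma)=1$. For each $a$ whose support contains a good point, let $P_a$ be the corresponding function $P$. Sum over these $a$ the nilsequences that Lemma \ref{lem:cover} gives for $\phi_a$ and $P_a$. The sum is 1-bounded, and it is uniformly $\approx e(\Psi(x))$ wherever $g'(x)$ is good.
\end{proof}

\section{Proof of the inverse theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\psi$ and $\alpha$ be given by Proposition \ref{prop:psi}. By Proposition \ref{prop:top} and Theorem \ref{thm:99}, $\psi\approx\psi_0$, where $\psi_0$ is 1-bounded and is a sum of a controlled number of nilsequences of degree $k$. By (U1), (U2) and Proposition \ref{prop:psi}, the quantity
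\[
\Big|\E_x\,\big(f\,\ov{\psi_0\alpha}\big)(x+t)\;\big(\ov f\psi_0\big)(x)\;\ov{\nu_t(x)}\Big|
\]
is large for a dense set of $t$, where $\nu$ is a family of degree $k-2$.

Expand $\psi_0$ as a sum, expand $\nu_t$ in products by (N1), and apply the pigeonhole principle. We obtain a nilsequence $\phi$ of degree $k$, a 1-bounded function $\alpha_1$ and nilsequences $\nu'_t$ of degree $k-2$ such that
\[
\E_t\big|\E_x\,\nu_t'(x)\,\alpha_1(x)\,(f\ov\phi)(x+t)\big|\ge\exp(-L^{O(1)}).
\]
By Lemma \ref{lem:vertex}, $\|f\ov\phi\|_{U^k}\ge\exp(-L^{O(1)})$. By the inductive hypothesis, there is a nilsequence $\phi'$ of degree $k-1$ with $|\E f\,\ov{\phi\phi'}|\ge\exp(-L^{O(1)})$. The product $\phi\phi'$ is a nilsequence of degree $k$ and size $\exp(L^{O(1)})$.

The proof used only $O(1)$ exponents $c$ and $O(1)$ large quantities, all independent of $C$. So we can fix $C$ in terms of $k$ alone. Since $L=(\log(10/\delta))^C$, the induction is complete.
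\end{proof}

\end{document}
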